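# GROUND STATE ENERGY OF THE DILUTE BOSE GAS IN A RANDOM POTENTIAL: THE HUANG–MENG CORRECTION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a dilute three-dimensional Bose gas with a repulsive interaction (hard spheres included) in a weak Gaussian random potential, in the thermodynamic limit. We prove the formula for the ground state energy predicted by the theory of Huang and Meng, with an error smaller than the Lee–Huang–Yang term. We also prove that the superfluid density does not exceed the value which they predicted. The main tool is a deterministic comparison theorem: the excess of the energy over its Gross–Pitaevskii value is almost monotone with respect to the density profile.

## 1. Introduction

Our subject is the ground state energy $E_N(W)$ of the Hamiltonian

$$
\sum_{i=1}^N\big(-\Delta_i+W(x_i)\big)+\sum_{i<j}v(x_i-x_j), \tag{1.1}
$$

which describes $N$ bosons in a three-dimensional torus $\Lambda$. The interaction $v$ is nonnegative and has scattering length $a$. The potential $W$ is a centred stationary Gaussian field with spectral density $S$. We first let $|\Lambda|\to\infty$ at fixed density $\rho=N/|\Lambda|$, and then take $\rho$ small.

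For $W=0$ the energy per unit volume is given, up to $o(\rho^{5/2})$, by the Lee–Huang–Yang formula

$$
e_0(\rho)=4\pi a\rho^2+\tfrac{512\sqrt\pi}{15}(a\rho)^{5/2}. \tag{1.2}
$$

The first term was established in [8] and [19], and the second in [22], [9], [2], [3] (see Section 2).

In 1992 Huang and Meng [15] treated weak disorder within Bogoliubov's approximation (see also [11], and [1] for the energy). Their theory predicts that the energy and the superfluid density $\rho_s$ satisfy

$$
\frac{E_N(W)}{|\Lambda|}\simeq e_0(\rho)-\rho\int\frac{S(p)}{|p|^2+16\pi a\rho}\,\frac{dp}{(2\pi)^3}, \tag{1.3}
$$

$$
\rho_s\simeq\rho-\frac43\,\rho\int\frac{S(p)}{(|p|^2+16\pi a\rho)^2}\,\frac{dp}{(2\pi)^3}. \tag{1.4}
$$

When $S$ is of order $\rho$, the joint effect of disorder and interaction in (1.3) has the same order as the Lee–Huang–Yang term. To our knowledge neither prediction has been derived from (1.1).

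In this regime we prove (1.3) up to $o(\rho^{5/2})$, and the inequality $\le$ in (1.4) up to $o(\rho^{3/2})$ (see Section 3). The estimates are uniform with respect to the correlation length of $W$, which can be as short as the range of $v$. We do not prove the opposite inequality in (1.4), nor the prediction of [15] on the condensate fraction.

In Section 4 we divide the ground state by $\prod_i\sqrt{z(x_i)}$, where $z$ is the Gross–Pitaevskii density, as in [18], Chapter 6, and we bound its correlation functions. In Section 5 we show that its logarithmic gradient is close to that of

$$
\prod_i\sqrt{z(x_i)}\ \prod_{i<j}f(x_i-x_j), \tag{1.5}
$$

where $f$ is a truncated scattering solution. Capacitary test functions, and their product with a corrector for the medium, are techniques developed for perforated domains in [6] and [7]. Here the holes seen by one particle are the other particles.

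This approximation has relative error $\rho^{2/7}$, while (1.3) requires $o(\rho^{1/2})$. In Section 6 we therefore use it only to estimate a derivative of the energy. By removing one particle from the ground state we prove that, when $z$ is lowered by a relative amount $\delta$, the excess over the Gross–Pitaevskii energy increases at most by a relative amount of about $\delta\rho^{2/7}$. The disorder makes $z$ oscillate by a relative amount of about $\rho^{1/4}$, and $\frac14+\frac27>\frac12$. We can thus place $z$ between two constants and apply (1.2) to both. The probabilistic estimates are in Section 7.

We close with the nearest rigorous results. Second order expansions with an external potential were obtained in [5] and [20] in the Gross–Pitaevskii limit, where the size of the system is comparable to the healing length $(a\rho)^{-1/2}$. Random potentials were treated in [21] and [16] in a one-dimensional Gross–Pitaevskii limit, and in [4] for interactions which become weaker as $N$ grows.

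*Contents*

1. Introduction
2. Preliminaries
3. Results for Gaussian potentials
4. Bounds on the correlation functions
5. A corrector result
6. A comparison theorem
7. Proofs of the results for Gaussian potentials

## 2. Preliminaries

This section fixes the notation and states the known results that we use.

*Notation*

Let $\Lambda=(\mathbb R/L\mathbb Z)^3$ and $\operatorname{av}\phi=|\Lambda|^{-1}\int_\Lambda\phi$. The interaction $v:\mathbb R^3\to[0,+\infty]$ is measurable and radial, and for some $\alpha\in(0,1]$

$$
v(x)=0\ \text{ for }|x|>1,\qquad v(x)\ge\alpha\ \text{ for }|x|\le\alpha. \tag{2.1}
$$

For bounded $W$, the number $E_N(W)$ is the minimum of the quadratic form of (1.1) over the normalized symmetric functions of $H^1(\Lambda^N)$. It does not change if symmetry is dropped, and it is concave in $W$. If $v$ is replaced by $\min\{v,k\}$ and $k\to\infty$, then both $E_N(W)$ and $a$ converge to their values for $v$, by monotone convergence of forms.

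All statements are meant for $\rho\le\rho_0$ and $L\ge L_0(\rho)$. In Sections 4–6 these thresholds and the positive constants $c,C$ depend only on $\alpha$, and on an integer $k$ where indicated. Elsewhere they may also depend on $v$ and on the constant $S_0$ of (3.1). We set

$$
\varepsilon=\tfrac1{200},\quad \eta=\rho^{2/7},\quad b=\rho^{-1/3},\quad \ell=\rho^{-3/7},\quad \delta=\rho^{13/56-\varepsilon},
$$

and we use freely the relations

$$
\begin{gathered}
\rho b^2=b^{-1}\ll\eta,\qquad \rho\ell=\eta^2,\qquad \rho\ell^2=\eta^{1/2},\qquad \rho\ell^3=\eta^{-1},\\
\rho b\ell\le\eta^{1/2},\qquad \eta\ll\delta\ll\eta^{1/2},\qquad \delta\eta\rho^{-\varepsilon}\le\rho^{1/2+\varepsilon}.
\end{gathered}
$$

The function $\omega(x)=\min\{\rho^{1/56},\,\rho^{15/56}(1+|x|)\}$ satisfies

$$
\int_{\mathbb R^3}\omega^2(1+|x|)^{-4}dx\le C\eta. \tag{2.2}
$$

We call $h\in C^2(\Lambda)$ *slow* if $\frac13\le h\le3$ and $|h(x)-h(y)|\le4\omega(x-y)$.

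*The homogeneous gas*

**Theorem 2.1.** *The quotient $E_k(0)/|\Lambda|$ converges as $L\to\infty$ and $k/|\Lambda|\to\rho$. There is $\tau\in(0,\varepsilon]$ such that the limit equals $e_0(\rho)+O(\rho^{5/2+\tau})$.*

The lower bound is proved in [9]. The upper bound is proved in [2] for hard spheres and in [3] in general. Setting $D(k)=E_k(0)-4\pi ak^2/|\Lambda|$, we deduce that

$$
\Big|\frac{D(k)}{|\Lambda|}-\tfrac{512\sqrt\pi}{15}(a\rho)^{5/2}\Big|\le C\rho^{5/2+\tau}\qquad\text{if }\ \Big|\frac{k}{\rho|\Lambda|}-1\Big|\le3\delta. \tag{2.3}
$$

*The scattering solution*

Let $v$ be bounded. The radial solution $f_0$ of $\Delta f_0=\frac12vf_0$ which tends to $1$ at infinity satisfies $0<f_0\le1$, and $f_0=1-a/|x|$ for $|x|\ge1$. Moreover $\int vf_0=8\pi a$ and $c\le a\le1$ (see [18], Appendix C).

Let $\zeta$ be a smooth radial cut-off, equal to $1$ on $B_{1/2}$ and supported in $B_1$. We define

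$$
f=1-\zeta(\cdot/b)(1-f_0),\qquad g=\nabla f/f,\qquad P=|g|^2+\tfrac12v,\qquad U=\tfrac12v-\Delta f/f.
$$

Then $|U|\le Cb^{-3}$, and $U$ is supported in $\{b/2\le|x|\le b\}$. Since $\int Uf=4\pi a$ and $\int Pf^2=\int Uf^2$, we have

$$
\operatorname{div}g=\tfrac12v-U-|g|^2,\qquad \int U=4\pi a+O(\eta),\qquad \int Pf^2=4\pi a+O(\eta). \tag{2.4}
$$

Multiplying the first identity by $\phi^2$ and integrating by parts, we obtain

$$
\int|g|^2\phi^2\le\int\big(4|\nabla\phi|^2+(v+2|U|)\phi^2\big). \tag{2.5}
$$

With $\gamma(x)=(1+|x|)^{-2}1_{\{|x|\le b\}}$ we also have

$$
|g|\le C\gamma\,(1+P)^{1/2},\qquad P\le C\gamma^2(1+P). \tag{2.6}
$$

*Two facts from elliptic theory*

(E1) Let $m\ge0$ be a $C^1$ function with $-\operatorname{div}(A\nabla m)\le Km$ weakly in a unit cube, where $A$ is bounded and uniformly elliptic. Then the value of $m$ at the centre is at most $C\int m$. Here $C$ depends only on the dimension, $K$, and the ellipticity constants ([13], Theorem 4.1).

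(E2) Let $\phi$ be bounded, supported in a ball $B\subset\mathbb R^3$, and of zero integral. Bogovskii's integral operator gives $w\in H^1_0(B,\mathbb R^3)$ with $\operatorname{div}w=\phi$ and $|w(x)|\le C\int|\phi(y)|\,|x-y|^{-2}dy$, where $C$ is absolute ([10], Section III.3).

## 3. Results for Gaussian potentials

Here we state the main results. They are proved in Section 7.

Let $S$ be an even function, which may depend on $\rho$, such that

$$
0\le S(p)\le S_0\,\rho\,(1+|p|)^{-8}. \tag{3.1}
$$

Let $W$ be the real centred Gaussian field on $\Lambda$ with covariance $|\Lambda|^{-1}\sum_pS(p)e^{ip\cdot(x-y)}$, where $p\in(2\pi/L)\mathbb Z^3$. We set

$$
\kappa^2=16\pi a\rho,\qquad I_j(S)=\frac1{|\Lambda|}\sum_p\frac{S(p)}{(|p|^2+\kappa^2)^j}.
$$

**Theorem 3.1.** *Assume (2.1) and (3.1), and let $N=\rho|\Lambda|$. Then*

$$
\mathbb E\,\Big|\frac{E_N(W)}{|\Lambda|}-e_0(\rho)+\rho I_1(S)\Big|\le C\rho^{5/2+\tau}.
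$$

For $k\in\mathbb R^3$ let $E_N(W,k)$ be the bosonic ground state energy obtained by replacing each gradient $\nabla_j$ by $\nabla_j+ik$. Denoting the canonical basis by $(\mathbf e_l)$, we define the superfluid density, averaged over directions, by

$$
\rho_s=\frac1{3|\Lambda|}\sum_{l=1}^3\limsup_{t\to0}\frac{E_N(W,t\mathbf e_l)-E_N(W)}{t^2}.
$$

**Theorem 3.2.** *Under the same hypotheses,*

$$
\mathbb E\rho_s\le\rho-\tfrac43\rho I_2(S)+C\rho^{3/2+\tau/2}.
$$

**Remark 3.3.** Short range disorder corresponds to $S=16\pi^2a^2\rho\,\mathcal R\,\Gamma$, where $\mathcal R>0$ is arbitrary and $\Gamma$ is a fixed continuous function with $\Gamma(0)=1$. Letting $L\to\infty$ and then $\rho\to0$, we obtain

$$
\frac{\mathbb E\,E_N(W)}{|\Lambda|}=4\pi a\rho^2-\rho\int\frac{S(p)}{|p|^2}\frac{dp}{(2\pi)^3}+\Big(\frac{512\sqrt\pi}{15}+16\pi^{3/2}\mathcal R\Big)(a\rho)^{5/2}+o(\rho^{5/2}),
$$

$$
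\frac{\mathbb E\rho_s}{\rho}\le1-\frac43\,\frac{\sqrt\pi}2\,\mathcal R\sqrt{\rho a^3}+o(\rho^{1/2}).
$$

The integral is the one-particle second Born term, which in [1] is absorbed in the coupling constant. The other coefficients are those of formulas (3) and (5) of [1].

## 4. Bounds on the correlation functions

In this section and the next $v$ is bounded, but no constant depends on $\sup v$. We show that the correlation functions of the ground state are bounded by multiples of those of an ideal gas.

*The transformed problem*

For a positive $z\in C^2(\Lambda)$ let

$$
W_z=\frac{\Delta\sqrt z}{\sqrt z}-8\pi az, \tag{4.1}
$$

so that $\sqrt z$ solves the Gross–Pitaevskii equation with potential $W_z$. We fix $z$, a measurable function $R$, and an integer $N$ such that

$$
z/\rho\text{ is slow},\qquad |z/\rho-1|\le3\delta,\qquad |R|\le\eta\rho,\qquad \Big|N-\int z\Big|\le\eta\rho|\Lambda|. \tag{4.2}
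$$

We write $z_i=z(x_i)$, $g_{ij}=g(x_i-x_j)$, and so on. The symbol $\sum'$ denotes a sum over distinct indices. Let $dz^k=\prod_{i\le k}z_i\,dx_i$ and $\lambda_k=E_k(W_z+R)$. Dividing the wave function by $\prod\sqrt{z_i}$ gives

$$
\lambda_k=\min_{\int F^2dz^k=1}\int\big(|\nabla F|^2+V_kF^2\big)dz^k,\qquad V_k=\sum_{i<j\le k}v_{ij}+\sum_{i\le k}(R_i-8\pi az_i).
$$

The eigenvalue $\lambda_k$ is simple, and its eigenfunction $F_k$ is positive, symmetric, and $C^1$. We set

$$
F=F_N,\qquad s_i=\frac{\nabla_iF}F,\qquad \langle A\rangle=\int AF^2dz^N,\qquad [A]=\frac{\langle A\rangle}{\rho^2|\Lambda|},
$$

$$
m_k(x_1,\dots,x_k)=\frac{N!}{(N-k)!}\int F^2\prod_{i>k}z_i\,dx_i .
$$

We write $m=m_1$, so that $n=zm$ is the particle density. For Sobolev functions $\psi$ and vector fields $A$, the Euler equation and integration by parts read

$$
\Big\langle\sum_i\big(\nabla_i\psi\cdot s_i+\psi|s_i|^2\big)+\psi V_N\Big\rangle=\lambda_N\langle\psi\rangle, \tag{4.3}
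$$

$$
\big\langle z_i^{-1}(\operatorname{div}_iA+2A\cdot s_i)\big\rangle=0. \tag{4.4}
$$

**Lemma 4.1.** *For $0\le k\le2\rho|\Lambda|$ we have $|\lambda_{k+1}-\lambda_k|\le C\rho$.*

*Proof.* Since $v\ge0$, we have $\lambda_{k+1}\ge\lambda_k-C\rho$. For the other inequality we use the trial function $\phi F_k$, where

$$
\phi=\min\Big\{1,\ \min_{j\le k}\,(|x_{k+1}-x_j|-1)^+\Big\}.
$$

Its squared norm is at least $c\rho|\Lambda|$, the new interaction terms vanish, and $\int|\nabla\phi|^2F_k^2dz^{k+1}\le C\rho k$. By the equation for $F_k$, its Rayleigh quotient is at most $\lambda_k+C\rho$. ∎

The next lemma is the classical Jastrow form of Dyson's upper bound (see [8] and the introduction of [2]).

**Lemma 4.2.** *We have $\lambda_N+4\pi a\int z^2\le C\eta\rho^2|\Lambda|$.*

*Proof.* We use the trial function $\prod_{i<j}f_{ij}$. Let $Q_k=\int\prod_{i<j\le k}f_{ij}^2\,dz^k$. Since $\int(1-f^2)\le Cb^2$, for $k<N$ we have

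$$
Q_{k+1}\ge Q_k\Big(\int z-C\rho kb^2\Big)\ge(1-C\eta)NQ_k.
$$

For $k\le3$ the $k$-particle density of the trial state is therefore at most $(1+C\eta)\prod_{i\le k}z_i\prod_{i<j\le k}f_{ij}^2$. Its one-particle density has integral $N$, hence differs from $z$ by at most $C\eta\rho|\Lambda|$ in $L^1$. Consequently

$$
\lambda_N\le(1+C\eta)\int Pf^2\int z^2+C\rho^3|\Lambda|\Big(\int f|\nabla f|\Big)^2-8\pi a\int z^2+C\eta\rho^2|\Lambda|.
$$

We conclude by (2.4) and the bound $\int f|\nabla f|\le Cb$. ∎

*Pointwise bounds*

**Lemma 4.3.** *For every fixed $k$ we have $m_k\le C_k$. Moreover, for every unit ball $B\subset\Lambda^k$,*

$$
\frac{N!}{(N-k)!}\big\langle(1+|s_1|^2+P_{12})\,1_B(x_1,\dots,x_k)\big\rangle\le C_k\rho^k, \tag{4.5}
$$

*where $P_{12}$ is omitted if $k=1$.*

*Proof.* We argue as in [14]. Take in (4.3) a function $\psi\ge0$ of $x_1,\dots,x_k$. The remaining particles contribute at least $\lambda_{N-k}\langle\psi\rangle$, so Lemma 4.1 gives

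$$
\Big\langle\sum_{i\le k}\big(\nabla_i\psi\cdot s_i+\psi|s_i|^2\big)+\psi\sum_{j>1}v_{1j}\Big\rangle\le C_k\rho\langle\psi\rangle.
$$

Dropping the nonnegative terms, or taking $\psi=\phi^2$, we obtain respectively

$$
\int\nabla\psi\cdot\nabla m_k\,dz^k\le C_k\rho\int\psi\,m_k\,dz^k, \tag{4.6}
$$

$$
\Big\langle\phi^2\Big(|s_1|^2+\sum_{j>1}v_{1j}\Big)\Big\rangle\le C_k\big\langle|\nabla\phi|^2+\rho\phi^2\big\rangle. \tag{4.7}
$$

Let $N_Q$ be the number of particles in $Q$, and let $\mathcal M$ be the supremum of $\langle N_Q^k\rangle$ over all cubes $Q$ of side $\rho^{-1/2}$. Divide such a cube into $J\ge k$ cubes $q$ of side $d\ge1$. By (2.1) and the Poincaré–Sobolev inequality $\|u-u_q\|_{L^6(q)}\le C\|\nabla u\|_{L^2(q)}$, where $u_q$ is the mean value, we have

$$
\int_q\big(|\nabla u|^2+v(\cdot-y)u^2\big)\ge cd^{-3}\int_qu^2\qquad\text{for every }y\in q.
$$

We apply this to $F$, as a function of $x_1$, in each $q$ which contains another particle. At most $J$ particles in $Q$ are alone in their small cube. In (4.7) we take for $\phi$ a product of cut-offs equal to $1$ on $Q$, supported in $3Q$, and with gradient at most $C\rho^{1/2}$. By symmetry we get

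$$
\big\langle(N_Q-J)^+(N_Q-1)\cdots(N_Q-k+1)\big\rangle\le C_k\rho d^3\mathcal M.
$$

Hence $\mathcal M\le(2J)^k+C_k\rho d^3\mathcal M$. Choosing $\rho d^3$ comparable to a small constant, we find $\mathcal M\le C_k\rho^{-k/2}$. By Hölder's inequality the mean of $m_k$ on every cube of $\Lambda^k$ of side $\rho^{-1/2}$ is at most $C_k$. Now (4.6) and (E1), after rescaling, give $m_k\le C_k$.

Finally, let $\phi$ be a cut-off of $B$. Then (4.5) follows from (4.7) and from (2.5), applied to $\phi F$ in the variable $x_1$. ∎

**Remark 4.4.** Covering $\Lambda^k$ by unit balls and using (2.6), we obtain the following rule. Consider a sum over $k$ distinct indices of a nonnegative kernel multiplied by at most two factors $|g|$, or by one factor $P$, or by one factor $|s_i|^2$. Replace $|g|$, $P$, $|s_i|^2$ by $\gamma$, $\gamma^2$, $1$, and take the supremum over unit balls. The expectation of the sum is at most $C_k\rho^k$ times the integral of the resulting function over $\Lambda^k$.

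In particular, using (2.2),

$$
\Big[{\sum}'|g_{ij}||g_{ik}|\Big]+\Big[{\sum}'\omega_{ij}^2P_{ij}\Big]+\Big[\sum_i\Big(\sum_{j\ne i}\omega_{ij}|g_{ij}|\Big)^2\Big]\le C\eta,\qquad \Big[{\sum}'|g_{ij}|\Big]\le Cb. \tag{4.8}
$$

An additional index confined to a region of diameter $Cb$ costs a factor $C\rho b^3=C$. Thus, for cubes $q,q',q''$ of side at most $2b$,

$$
\langle N_q^k\rangle\le C_k,\qquad \Big\langle N_{q'}N_{q''}{\sum}'1_q(x_i)|g_{ij}|\Big\rangle\le C\rho b. \tag{4.9}
$$

## 5. A corrector result

We now compare the ground state with (1.5). The difference between their logarithmic gradients in $x_i$ is

$$
r_i=s_i-\sum_{j\ne i}g_{ij}.
$$

Let $\chi$ be smooth, even, and supported in $B_\ell$, with $0\le\chi\le C\ell^{-3}$ and $\int\chi=1$. We introduce the signed measure $\sigma=\sum_jz_j^{-1}\delta_{x_j}-dx$, and we denote by $\sigma_i$ the same measure without the $i$-th Dirac mass. We set

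$$
\xi=\chi*\sigma,\qquad Y=\eta+\Big[\sum_i|r_i|^2\Big]+\langle\operatorname{av}\xi^2\rangle.
$$

**Theorem 5.1.** *Assume (4.2). Then $Y\le C\eta$ and $\operatorname{av}|n-z|\le C\eta^{1/2}\rho$.*

The proof rests on three lemmas. Lemma 4.3 gives $\langle\xi(x)^4\rangle\le C$ for every $x$, and (4.8) gives

$$
\operatorname{av}|\nabla m|\le C\rho\Big[\sum_i|s_i|\Big]\le C\big((\rho Y)^{1/2}+\rho b\big). \tag{5.1}
$$

Let $\beta(x)=(b+|x|)^{-1}1_{\{|x|\le2\ell\}}$.

**Lemma 5.2.** *Let $|A(x,y)|\le\beta(x-y)^2$ and $A_i=\int A(x_i,y)\,\sigma_i(dy)$. Then*

$$
\Big\langle\sum_i|A_i|^2\Big\rangle\le C(\eta Y)^{1/2}|\Lambda|.
$$

*Proof.* We may assume that $A$ is scalar. Write $A=A^1+A^0$, where

$$
A^1(x,y)=(\chi*\chi)(x-y)\int A(x,y')\,dy'.
$$

The last integral is $O(\ell)$, so $|A^1_i|\le C\ell\big((\chi*|\xi|)(x_i)+\eta\big)$. Since $\sum_i\chi(x_i-\cdot)\le C\rho(1+\xi)$, we get

$$
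\Big\langle\sum_i|A_i^1|^2\Big\rangle\le C\rho\ell^2\big(\langle\operatorname{av}\xi^2(1+\xi)\rangle+\eta^2\big)|\Lambda|\le C(\eta Y)^{1/2}|\Lambda|,
$$

by the Cauchy–Schwarz inequality and the bound on $\langle\xi^4\rangle$.

The kernel $A^0$ is bounded by $C\beta^2$ and has zero integral in $y$. Thus $A_i^0=\sum_{j\ne i}A^0(x_i,x_j)/z_j$. By (E2) we can write $A^0=\operatorname{div}_yw$ with $|w(x,y)|\le C\beta(x-y)$.

We expand $|A_i^0|^2$ as a double sum over $j$ and $k$. The terms $j=k$ contribute at most $C|\Lambda|\int\beta^4\le C\eta|\Lambda|$. In the other terms we use (4.4) in the variable $x_j$. Their contribution is then at most

$$
C\Big\langle\sum_j|s_j|T_j\Big\rangle,\qquad\text{where}\quad T_j=\rho^{-2}\sum_{i,k}\beta_{ij}\beta_{ik}^2 .
$$

Partition $\Lambda$ into equal cubes of side between $b$ and $2b$. For $x_j$ in a given cube, $T_j$ is bounded by a linear combination of the products $N_{q'}N_{q''}$, with nonnegative deterministic coefficients whose sum is at most $C\ell^3$. By (4.9),

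$$
\Big\langle\sum_jT_j^2\Big\rangle\le C\rho\ell^6|\Lambda|,\qquad \Big\langle{\sum}'T_j|g_{jk}|\Big\rangle\le C\rho^2b\ell^3|\Lambda|\le C\eta|\Lambda|.
$$

Therefore $\langle\sum_j|s_j|T_j\rangle\le C(\eta^{3/4}Y^{1/2}+\eta)|\Lambda|$, which completes the proof. ∎

For a function $\phi$ on $\Lambda$ we define

$$
\mathcal Q(\phi)=4\pi a\operatorname{av}\big(\phi\,(2m-1)\big)+4\pi a\big\langle\operatorname{av}\big((\chi*\phi)\,\xi^2\big)\big\rangle.
$$

**Lemma 5.3.** *If $|\phi|\le C$, then*

$$
\frac1{|\Lambda|}\iint U(x-y)\phi(y)m_2(x,y)\,dx\,dy=\mathcal Q(\phi)+O(\eta^{1/4}Y^{3/4}).
$$

*Proof.* For a kernel $K$ let

$$
\mathcal C(K)=\frac1{|\Lambda|}\iint K(x,y)\big(m_2(x,y)-m(x)-m(y)+1\big)\,dx\,dy.
$$

Suppose that $|K|\le Cb^{-3}1_{\{|x-y|\le b\}}+C\ell^{-3}1_{\{|x-y|\le2\ell\}}$, and that $K$ has zero integral in one of its variables. We claim that

$$
|\mathcal C(K)|\le C\eta^{1/4}Y^{3/4}. \tag{5.2}
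$$

By symmetry we may assume that this variable is $x$. By (E2) we have $K=\operatorname{div}_xA$ with $|A|\le C\beta^2$. Since $\sigma_i$ does not depend on $x_i$, formula (4.4) gives

$$
|\Lambda|\,\mathcal C(K)=\Big\langle\sum_iz_i^{-1}\operatorname{div}_iA_i\Big\rangle=-2\Big\langle\sum_iz_i^{-1}s_i\cdot A_i\Big\rangle.
$$

Let $G_i$ be the sum of the $g_{ij}$ with $j\ne i$ and $|x_i-x_j|\le1/\eta$. By Remark 4.4 we have $[\sum_i|s_i-G_i|^2]\le CY$. By Lemma 5.2 the contribution of $s_i-G_i$ to $\mathcal C(K)$ is therefore $O(\eta^{1/4}Y^{3/4})$.

To treat $G_i$, note that $\rho^{-1}\beta^2\le b\le\ell$, so for every $j\ne i$

$$
|A_i|\le C\ell+C\rho^{-1}\sum_{k\ne i,j}\beta_{ik}^2.
$$

By Remark 4.4 the contribution of $G_i$ is at most $C\rho\ell/\eta=C\eta$. This proves (5.2).

Now let $\bar U=\int U$ and

$$
K_0=U(x-y)\phi(y),\qquad K_1=\bar U(\chi*\chi)(x-y)\phi(y),
$$

$$
K_2=\bar U\int\chi(x-x')\,(\chi*\phi)(x')\,\chi(x'-y)\,dx'.
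$$

The kernel $K_0-K_1$ has zero integral in $x$, and $K_1-K_2$ has zero integral in $y$. Hence (5.2) applies to both. Expanding $\xi^2$, we find

$$
\mathcal C(K_2)=\bar U\big\langle\operatorname{av}\big((\chi*\phi)\xi^2\big)\big\rangle-\frac1{|\Lambda|}\Big\langle\sum_iz_i^{-2}K_2(x_i,x_i)\Big\rangle,
$$

and the last term is $O(\rho^{-1}\ell^{-3})=O(\eta)$.

It remains to add $|\Lambda|^{-1}\iint K_0\,(m(x)+m(y)-1)$. Replacing $m(x)$ by $m(y)$ here costs at most $Cb\operatorname{av}|\nabla m|\le C(\eta Y)^{1/2}$, by (5.1). Replacing $\bar U$ by $4\pi a$ costs $O(\eta)$. ∎

**Lemma 5.4.** *If $h$ is slow, then*

$$
\Big[{\sum}'h_i\,(2r_i\cdot g_{ij}+P_{ij})\Big]=\mathcal Q(hz^2/\rho^2)+O(\eta^{1/4}Y^{3/4}).
$$

*Proof.* Let $\Theta_{ij}=h_jz_j/z_i$. By (4.4) we have $\langle\Theta_{ij}(2s_i\cdot g_{ij}+(\operatorname{div}g)_{ij})\rangle=0$. Using (2.4) and (4.8), we obtain

$$
\Big[{\sum}'\Theta_{ij}(2r_i\cdot g_{ij}+P_{ij})\Big]=\Big[{\sum}'\Theta_{ij}U_{ij}\Big]+O(\eta).
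$$

The first term on the right is the quantity of Lemma 5.3, with $\phi=hz^2/\rho^2$. Since $h$ and $z/\rho$ are slow,

$$
|\Theta_{ij}-h_i|\le C\omega_{ij},\qquad |\Theta_{ij}+\Theta_{ji}-h_i-h_j|=|z_j-z_i|\,\Big|\frac{h_j}{z_i}-\frac{h_i}{z_j}\Big|\le C\omega_{ij}^2.
$$

We use the first bound for the term with $r_i$, and the second for the symmetric term $P_{ij}$. By (4.8), replacing $\Theta_{ij}$ by $h_i$ on the left costs at most $C(\eta Y)^{1/2}$. ∎

*Proof of Theorem 5.1.* We have

$$
\sum_i|s_i|^2+\sum_{i<j}v_{ij}=\sum_i|r_i|^2+{\sum}'(2r_i\cdot g_{ij}+P_{ij})+{\sum}'g_{ij}\cdot g_{ik}.
$$

Lemma 5.4 with $h=1$, together with (4.8) and (4.2), gives

$$
\frac{\lambda_N+4\pi a\int z^2}{\rho^2|\Lambda|}\ge\Big[\sum_i|r_i|^2\Big]+c\langle\operatorname{av}\xi^2\rangle-C\eta^{1/4}Y^{3/4}.
$$

By Lemma 4.2 it follows that $Y\le C\eta^{1/4}Y^{3/4}$, so $Y\le C\eta$. Since $\chi*m-1=\langle\xi\rangle$, from (5.1) we get

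$$
\operatorname{av}|m-1|\le\ell\operatorname{av}|\nabla m|+Y^{1/2}\le C\eta^{1/2}. \qquad ∎
$$

## 6. A comparison theorem

The following theorem compares an inhomogeneous gas with two homogeneous ones. It involves no randomness and does not rely on Theorem 2.1.

**Theorem 6.1.** *Assume (2.1) and let $N=\rho|\Lambda|$. Let $z=\rho e^u$ with $u\in C^2(\Lambda)$, let $R$ be measurable, and assume that*

$$
|u|\le\rho^{1/4-\varepsilon},\qquad|\nabla u|\le\rho^{1/2-\varepsilon},\qquad|R|\le\rho^{7/5},\qquad|\operatorname{av}e^u-1|\le\rho^{1/3}. \tag{6.1}
$$

*Then there are integers $N_\pm$, independent of $v$, such that $|N_\pm/N-1|\le3\delta$ and*

$$
D(N_-)-C\rho^{5/2+\varepsilon}|\Lambda|\le E_N(W_z+R)+4\pi a\int z^2-\rho\int R\le D(N_+)+C\rho^{5/2+\varepsilon}|\Lambda|.
$$

Since the constants depend only on $\alpha$, truncation reduces the proof to the case of bounded $v$, which we assume from now on in this section.

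*Removing one particle*

**Lemma 6.2.** *Assume (4.2) with $R=0$, and let $\mu=\lambda_N-\lambda_{N-1}$. For every slow $h$ we have*

$$
\frac12\int z\nabla h\cdot\nabla m+8\pi a\int hz^2(m-1)\le\mu\int hn+C\eta\rho^{2-\varepsilon}|\Lambda|. \tag{6.2}
$$

*Moreover $\mu\ge-C\eta\rho^{1-\varepsilon}$.*

*Proof.* We use the trial function $\tilde F=(\int h_1z_1F^2dx_1)^{1/2}$ for $N-1$ particles. Let $Z_{1j}$, $j\ge2$, be vector fields such that

$$
\int h_1z_1Z_{1j}F^2dx_1=0\qquad\text{for all }x_2,\dots,x_N. \tag{6.3}
$$

Then $\tilde F\nabla_j\tilde F=\int h_1z_1(s_j-Z_{1j})F^2dx_1$, and hence

$$
|\nabla_j\tilde F|^2\le\int h_1z_1|s_j-Z_{1j}|^2F^2dx_1.
$$

The energy of $\tilde F$ is at least $\lambda_{N-1}\langle h_1\rangle$. We subtract this inequality from (4.3) with $\psi=h_1$. Doing the same for every particle and summing, we obtain

$$
\frac12\int z\nabla h\cdot\nabla m-8\pi a\int hz^2m+\langle\Sigma\rangle\le\mu\int hn, \tag{6.4}
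$$

where

$$
\Sigma=\sum_ih_i|s_i|^2+{\sum}'h_i\big(v_{ij}+2s_j\cdot Z_{ij}-|Z_{ij}|^2\big).
$$

We now construct $Z_{ij}$ close to $g_{ji}$. Let $\theta$ be smooth, equal to $0$ on $B_2$ and to $1$ outside $B_3$. For $l=1,2,3$ set

$$
M^l=\frac{\operatorname{curl}(\theta\,\mathbf e_l\times x)}{2f^2}-\mathbf e_l .
$$

Then $|M^l|\le C\gamma^{1/2}$. Moreover $\operatorname{div}(f^2M^l)=-\partial_lf^2$, which means that $\frac12\operatorname{div}M^l+M^l\cdot g=-g^l$. With $\tilde s_{ij}=s_i-g_{ij}$, we define the components of $Z_{ij}$ by

$$
Z_{ij}^l=\frac{h_jz_j}{h_iz_i}\,\frac{\operatorname{div}_i(M_{ij}^lF^2)}{2F^2}=\frac{h_jz_j}{h_iz_i}\big(g^l_{ji}+M^l_{ij}\cdot\tilde s_{ij}\big).
$$

The first expression gives (6.3). The second gives

$$
Z_{ij}=g_{ji}+d_{ij},\qquad|d_{ij}|\le C\omega_{ij}|g_{ij}|+C\gamma_{ij}^{1/2}|\tilde s_{ij}|,
$$

and consequently

$$
2s_j\cdot Z_{ij}-|Z_{ij}|^2=|g_{ij}|^2+2\tilde s_{ji}\cdot g_{ji}+2\tilde s_{ji}\cdot d_{ij}-|d_{ij}|^2. \tag{6.5}
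$$

We claim that

$$
\Big[{\sum}'\gamma_{ij}^{1/2}|\tilde s_{ij}|^2\Big]\le C\eta\rho^{-\varepsilon}. \tag{6.6}
$$

Recall that $\tilde s_{ij}=r_i+\sum_{k\ne i,j}g_{ik}$. By Remark 4.4 the sum over $k$ contributes at most $C\rho b^2\le C\eta$. To treat $r_i$, let $N_i$ be the number of other particles within distance $b$ of $x_i$. Since $400\varepsilon=2$,

$$
\sum_{j\ne i}\gamma_{ij}^{1/2}\le N_i\le\rho^{-\varepsilon}+\rho^2N_i^{401}.
$$

As $|r_i|^2\le2|s_i|^2+2N_i\sum_{j\ne i}|g_{ij}|^2$, Remark 4.4 gives $\langle\sum_i|r_i|^2N_i^{401}\rangle\le C\rho|\Lambda|$. Together with Theorem 5.1 this proves (6.6).

By (6.6), (4.8), and Theorem 5.1, the last two terms of (6.5) contribute $O(\eta\rho^{-\varepsilon})$ to $[\Sigma]$. By (4.8) and Theorem 5.1 we can also replace $h_i\tilde s_{ji}\cdot g_{ji}$ by $h_jr_j\cdot g_{ji}$, with error $O(\eta)$. Expanding $|s_i|^2$ and using Lemma 5.4, we get

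$$
\begin{aligned}
[\Sigma]&\ge2\Big[{\sum}'h_i(2r_i\cdot g_{ij}+P_{ij})\Big]-C\eta\rho^{-\varepsilon}\\
&\ge8\pi a\rho^{-2}\operatorname{av}\big(hz^2(2m-1)\big)-C\eta\rho^{-\varepsilon}.
\end{aligned}
$$

Inserting this in (6.4) gives (6.2).

For $h=1$ the left hand side of (6.2) equals

$$
8\pi a\rho\Big(N-\int z\Big)+8\pi a\int(z-\rho)(n-z).
$$

This is $O(\eta\rho^2|\Lambda|)$ by (4.2) and Theorem 5.1, and the bound on $\mu$ follows. ∎

*Lowering the density profile*

We write $X_k(z)=E_k(W_z)+4\pi a\int z^2$.

**Lemma 6.3.** *Let $h$ be slow and $z_t=z_0e^{-t\delta h}$. Let $\nu_t$ be real numbers satisfying*

$$
-\dot\nu_t=\delta\int hz_t+\tfrac14\eta\rho|\Lambda|.
$$

*Assume that, for $0\le t\le1$, the function $z_t/\rho$ is slow, $|z_t/\rho-1|\le3\delta$, and $|\nu_t-\int z_t|\le\frac12\eta\rho|\Lambda|$. Then*

$$
X_{\lfloor\nu_1\rfloor}(z_1)\le X_{\lfloor\nu_0\rfloor}(z_0)+C\rho^{5/2+\varepsilon}|\Lambda|.
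$$

*Proof.* Consider the Lipschitz function

$$
\Phi(t)=\min_{0\le k\le2\rho|\Lambda|}\big\{X_k(z_t)+L^{-2}(k-\nu_t)^2\big\}.
$$

By Lemma 4.1 every minimizer $k$ satisfies $|k-\nu_t|\le CL^2$, and $\Phi(t)=X_{\lfloor\nu_t\rfloor}(z_t)+O(L^2)$. For large $L$ condition (4.2) therefore holds with $z=z_t$, $N=k$, and $R=0$. Let $m,n,\mu$ refer to this choice. Comparing $k$ with $k-1$, we get

$$
2L^{-2}(k-\nu_t)\le-\mu+L^{-2}. \tag{6.7}
$$

From (4.1) we compute

$$
\partial_tW_{z_t}=\delta\Big(-\frac{\operatorname{div}(z_t\nabla h)}{2z_t}+8\pi ahz_t\Big).
$$

The eigenvalue is simple, so its derivative is $\int n\,\partial_tW_{z_t}$. Hence $\partial_tX_k(z_t)$ equals $\delta$ times the left hand side of (6.2). By (6.2) and (6.7), at every point of differentiability of $\Phi$,

$$
\dot\Phi\le-\mu\Big(\tfrac14\eta\rho|\Lambda|-\delta\int h(n-z_t)\Big)+C\delta\eta\rho^{2-\varepsilon}|\Lambda|+CL.
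$$

By Theorem 5.1 and $\delta\ll\eta^{1/2}$, the expression in parentheses lies between $0$ and $\eta\rho|\Lambda|$. The lower bound on $\mu$ now gives $\dot\Phi\le C\rho^{5/2+\varepsilon}|\Lambda|$, and we integrate in $t$. ∎

*Proof of Theorem 6.1.* By (6.1) the functions $2\pm u/\delta$ are slow. We apply Lemma 6.3 twice:

- with $z_0=\rho e^{2\delta}$, $h=2-u/\delta$, and $\nu_1=N$, so that $z_1=z$; here we set $N_+=\lfloor\nu_0\rfloor$;
- with $z_0=z$, $h=2+u/\delta$, and $\nu_0=N$, so that $z_1=\rho e^{-2\delta}$; here we set $N_-=\lfloor\nu_1\rfloor$.

The hypotheses follow from (6.1), because $\nu_t-\int z_t$ has constant derivative $-\frac14\eta\rho|\Lambda|$ and $\rho^{1/3}\ll\eta$. For a constant $\bar z$ we have

$$
X_k(\bar z)=D(k)+4\pi a|\Lambda|\,(\bar z-k/|\Lambda|)^2.
$$

For $k=N_\pm$ and $\bar z=\rho e^{\pm2\delta}$ the last term is at most $C\eta^2\rho^2|\Lambda|\le C\rho^{5/2+\varepsilon}|\Lambda|$. This proves the theorem for $R=0$.

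By the variational principle, $E_N(W_z+R)-E_N(W_z)$ lies between the values of $\int Rn$ in the two ground states. Theorem 5.1 applies to both and gives

$$
\Big|\int R\,(n-\rho)\Big|\le C\rho^{12/5}\eta^{1/2}|\Lambda|\le C\rho^{5/2+\varepsilon}|\Lambda|. \qquad ∎
$$

## 7. Proofs of the results for Gaussian potentials

We now write $W$, outside a rare set, in the form required by Theorem 6.1. The exponential change of unknown is the one used for rough random potentials in [12].

*The density profile*

Let $\mathcal G=(-\Delta+\kappa^2)^{-1}$ and

$$
w_1=-\mathcal GW,\qquad c_1=\mathbb E|\nabla w_1|^2,\qquad w_2=\mathcal G(|\nabla w_1|^2-c_1),\qquad w=w_1+w_2.
$$

Then $\Delta w=\kappa^2w+W-|\nabla w_1|^2+c_1$, and (4.1) gives

$$
\begin{gathered}
W=W_{\rho e^{2w}}+8\pi a\rho-c_1+R_0,\\
R_0=8\pi a\rho\,(e^{2w}-1-2w)-2\nabla w_1\cdot\nabla w_2-|\nabla w_2|^2.
\end{gathered} \tag{7.1}
$$

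We say that a random field has *size* $A$ if, for every $k$, its supremum norm on any unit cube has $L^k(\mathbb P)$-norm at most $C_kA$.

**Lemma 7.1.** *The field $w_1$ has size $\rho^{1/4}$. The fields $W$, $\nabla w_1$, $w_2$, $\nabla^2w$ have size $\rho^{1/2}$, and $\nabla w_2$ has size $\rho|\log\rho|$. The variances of $\operatorname{av}w$, $\operatorname{av}w_1^2$, and $\operatorname{av}(\nabla w_1\cdot\nabla w_2)$ are at most $C(\rho)/|\Lambda|$.*

*Proof.* These fields are polynomials of degree at most two in Gaussian variables, so their moments are controlled by the second one. By the embedding of $H^2$ in $L^\infty$ on a unit cube, it suffices to bound the variances of each field and of its first two derivatives. For $L\ge2\pi/\kappa$ the sums over $p$ below are bounded by the corresponding integrals.

By (3.1) we have $\mathbb Ew_1^2\le C\rho/\kappa\le C\rho^{1/2}$, and $\mathbb E|\nabla^jw_1|^2\le C\rho$ for $1\le j\le4$. The same bound $C\rho$ holds for $W$ and its first two derivatives.

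Let $T(p)=|p|^2S(p)(|p|^2+\kappa^2)^{-2}$. By Wick's formula the spectral density of $|\nabla w_1|^2-c_1$ is at most

$$
\frac2{|\Lambda|}\sum_{p'}T(p')T(p-p')\le C\rho^2(|p|+\kappa)^{-1}(1+|p|)^{-8}.
$$

Therefore

$$
\mathbb E|\nabla^jw_2|^2\le C\rho^2\int|p|^{2j}(|p|+\kappa)^{-5}(1+|p|)^{-8}dp.
$$

This is at most $C\rho$ for $j=0$, and at most $C\rho^2|\log\rho|$ for $1\le j\le4$.

The bounds on the variances of the averages also follow from Wick's formula. For the cubic one, write it as $-\operatorname{av}\big((\mathcal G\Delta w_1)|\nabla w_1|^2\big)$. This is a sum over $p+p'+p''=0$ of products of three normalized Gaussian Fourier coefficients, with weights bounded by $C(\rho)|\Lambda|^{-3/2}(S(p)S(p'))^{1/2}$. The weights vanish when one of the momenta is zero, so there are no internal contractions. The variance is thus at most $C(\rho)|\Lambda|^{-3}(\sum_pS(p))^2$. The linear and quadratic averages are treated in the same way. ∎

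*The energy*

Theorem 3.1 is the case $R'=0$ of the following statement.

**Proposition 7.2.** *Under the hypotheses of Theorem 3.1, let $R'$ be a random field of size $\rho^{3/2}$, possibly dependent on $W$. Then*

$$
\mathbb E\,\Big|\frac{E_N(W+R')}{|\Lambda|}-e_0(\rho)+\rho I_1(S)-\rho\operatorname{av}R'\Big|\le C\rho^{5/2+\tau}. \tag{7.2}
$$

*Proof.* Partition $\Lambda$ into equal cubes of side between $1/\rho$ and $2/\rho$. Call a cube bad if, somewhere in it, $R'$ or one of the fields of Lemma 7.1 exceeds $\rho^{-\varepsilon/2}$ times its size. Let $\mathcal B$ be the union of the bad cubes and their neighbours. By Markov's inequality and a union bound, a given unit cube meets $\mathcal B$ with probability at most $C_k\rho^k$, for every $k$.

Choose a smooth $\psi$ with $0\le\psi\le1$ and $|\nabla\psi|+|\nabla^2\psi|\le C\rho$, equal to $0$ on the bad cubes and to $1$ outside $\mathcal B$. Set

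$$
u=2\psi w,\qquad z=\rho e^u,\qquad R=(R_0+R')1_{\Lambda\setminus\mathcal B},\qquad\tilde W=W_z+8\pi a\rho-c_1+R.
$$

Then $|\tilde W|\le1$, and $\tilde W=W+R'$ outside $\mathcal B$ by (7.1).

The first three conditions in (6.1) always hold. For the fourth, note that $|\operatorname{av}e^u-1|\le|\operatorname{av}u|+\rho^{1/2-2\varepsilon}$, and that $\mathbb E|\operatorname{av}u|\le C\rho^4$ for large $L$ by Lemma 7.1. So this condition fails with probability at most $C\rho^3$. As $|E_N(\tilde W)|\le C|\Lambda|$, this event is negligible for (7.2).

When (6.1) holds, Theorem 6.1 and (2.3) give

$$
\frac{E_N(\tilde W)}{|\Lambda|}=e_0(\rho)+\operatorname{av}\big(4\pi a(\rho^2-z^2)+\rho R-\rho c_1\big)+O(\rho^{5/2+\tau}).
$$

Outside $\mathcal B$ the function being averaged equals

$$
-4\pi a\rho^2(e^{2w}-1)^2-\rho\big(c_1+\kappa^2w+2\nabla w_1\cdot\nabla w_2+|\nabla w_2|^2-R'\big).
$$

There it differs by $O(\rho^{8/3})$ from

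$$
\rho R'-\rho\big(\kappa^2w_1^2+c_1+\kappa^2w+2\nabla w_1\cdot\nabla w_2\big).
$$

The set $\mathcal B$ contributes $O(\rho^3)$ in $L^1(\mathbb P)$ to each of the averages. The fields $w$ and $\nabla w_1\cdot\nabla w_2$ have mean zero, while $\kappa^2\mathbb Ew_1^2+c_1=I_1(S)$. The variance bounds of Lemma 7.1 now give (7.2) with $\tilde W$ in place of $W'=W+R'$.

It remains to compare $E_N(W')$ with $E_N(\tilde W)$. Partition $\Lambda$ into equal cubes $q$ of side between $\alpha/4$ and $\alpha/2$. By (2.1) the interaction is at least $\frac\alpha2\sum_qN_q(N_q-1)$. Hence, for every bounded $V$,

$$
E_N(V)\ge-C\sum_q\big(1+\sup_q|V|^2\big).
$$

Let $t=\rho^3$. We apply concavity to

$$
W'=(1-t)\tilde W+t\big(\tilde W+t^{-1}(W'-\tilde W)\big)
$$

and to the same identity with $W'$ and $\tilde W$ exchanged. Using $|E_N(\tilde W)|\le C|\Lambda|$, we obtain

$$
|E_N(W')-E_N(\tilde W)|\le C\sum_q\big(1+\sup_q|W'|^2\big)\big(t+t^{-1}1_{\{q\cap\mathcal B\ne\emptyset\}}\big).
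$$

The expectation of the right hand side is at most $C\rho^3|\Lambda|$. ∎

*The superfluid density*

*Proof of Theorem 3.2.* Let $\Psi$ be a real symmetric ground state for $W$, with density $n$. Following Leggett [17], we use the trial function $\Psi\exp\big(it\sum_j\phi_l(x_j)\big)$. It gives

$$
E_N(W,t\mathbf e_l)-E_N(W)\le t^2\int n\,|\mathbf e_l+\nabla\phi_l|^2.
$$

Let $y$ solve $\Delta y=w_1-\operatorname{av}w_1$, and take $\phi_l=-2\partial_ly$. Set $V=|\nabla^2y|^2-\Delta y$. Summing over $l$, and then using $\Psi$ as a trial function for $W-t\rho V$, we get for every $t>0$

$$
\rho_s\le\rho+\frac43\operatorname{av}(nV)\le\rho+\frac43\,\frac{E_N(W)-E_N(W-t\rho V)}{t\rho|\Lambda|}. \tag{7.3}
$$

We choose $t=\rho^{\tau/2}$. The field $W+t\rho\Delta y$ is Gaussian, with spectral density

$$
S_t(p)=S(p)\Big(1-\frac{t\rho}{|p|^2+\kappa^2}\Big)^2\quad\text{for }p\ne0,\qquad S_t(0)=S(0),
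$$

which satisfies (3.1). As in Lemma 7.1, the field $R'=-t\rho|\nabla^2y|^2$ has size $\rho^{3/2}$. Up to terms of order $C(\rho)/|\Lambda|$, which come from $p=0$, we have

$$
\mathbb ER'=-t\rho I_2(S),\qquad I_1(S_t)=I_1(S)-2t\rho I_2(S)+O(t^2\rho^{3/2}).
$$

Applying Proposition 7.2 to both energies in (7.3), we obtain

$$
\mathbb E\,\frac{E_N(W)-E_N(W-t\rho V)}{|\Lambda|}=-t\rho^2I_2(S)+O(\rho^{5/2+\tau}).
$$

The theorem follows from (7.3). ∎
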